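\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\dv}{{\rm div}\,}

\newtheorem{prop}{PROPOSITION}
\newtheorem{lemma}{LEMMA}
\newtheorem{note}{NOTE}
\newtheorem{defn}{DEFINITION}

\title{{\bf Sharp Level Repulsion in Deformed Random Matrices, with Applications to Smoothed Eigenvalue Problems}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies how strongly additive noise separates the eigenvalues of an arbitrary $N\times N$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix. We assume only that the negative log-density of the noise has Hessian at most $L$. The noise may be correlated, non-Gaussian and heavy-tailed. We prove that any interval $I$ contains $k$ or more eigenvalues with probability at most $(C\sqrt{LN}\,|I|/k)^{k+\beta k(k-1)/2}$, where $C$ is an absolute constant. The exponent and the scale are optimal. Earlier bounds with the correct scale and no condition on the matrix had exponent $k$ and required noise from the invariant Gaussian ensembles. As consequences, we obtain bounds of optimal order for the density of states, the norm of the inverse and the smallest eigenvalue gap. The results hold for a general class of log-gases at every $\beta>0$.
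\end{abstract}

\section{Introduction}

Eigenvalues of random matrices repel each other. In the Gaussian orthogonal and unitary ensembles (GOE and GUE), the probability of finding $k$ eigenvalues in a window of $\varepsilon$ mean spacings vanishes, as $\varepsilon\to0$, like $\varepsilon^{d_k}$, where
\begin{equation}\label{dk}
 d_k := k+\beta\,\frac{k(k-1)}{2}.
\end{equation}
Independent levels would give only $\varepsilon^k$. In many problems the matrix of interest is a sum $H=A+W$, where $W$ is noise and nothing is known about $A$. We ask whether the full repulsion survives in this situation, at the correct scale and uniformly in $A$. Two examples show where the question arises.

{\bf Motivating Example 1: Smoothed Eigenvalue Problems.}
The cost of inverting or diagonalizing a Hermitian matrix depends on its least singular value and on its smallest eigenvalue gap. Both can be zero. Smoothed analysis \cite{SST} adds noise to the input and asks how small these quantities can then be. A useful answer must hold for {\em every} input $A$, including inputs with highly degenerate spectra or enormous norms.

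{\bf Motivating Example 2: Disordered Hamiltonians.}
A Wegner estimate bounds the expected number of levels in an energy window, and a Minami estimate bounds the probability of several levels. In models built from random blocks, such estimates are applied to one block after conditioning on the rest of the system \cite{PSSS}. The rest then acts as a deterministic deformation over which one has no control.

Existing results treat either a general deformation or the full repulsion. For arbitrary $A$ and $W$ from the GOE or GUE with entries of order one, Aizenman, Peled, Schenker, Shamis and Sodin \cite{APSSS} proved that an interval $I$ contains at least $k$ eigenvalues with probability at most $(C\sqrt N|I|)^k/k!$; see also Bourgain \cite{Bourgain} for the norm of the inverse. This bound has the correct scale, but it shows no repulsion and its proof uses Gaussian invariance. For independent entries with bounded densities, Farrell and Vershynin \cite{FV} obtained $\|H^{-1}\|=O(N^2)$ with high probability, whereas the Gaussian order is $\sqrt N$. Nguyen, Tao and Vu \cite{NTV} proved gap estimates for very general entries, with polynomial losses when a deformation is present. In the other direction, Erd\H{o}s, Schlein and Yau \cite{ESY} obtained the exponent $d_k$ in the bulk of complex Wigner matrices with smooth entries and $A=0$. Repulsion estimates for matrices with a Gaussian component appear in \cite{BEYY,LY}. They lose small powers of $N$ and need regularity of the limiting or initial spectrum. To our knowledge, a bound with exponent $d_k$ at the correct scale, valid for every $A$ and every window, was not available even for GOE noise.

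In this paper, we prove such a bound for all $k$, with constants independent of $k$, $N$ and $A$. We use neither a local law nor information about eigenvectors. The proof rests on one property of the eigenvalue distribution: its likelihood ratio against an undeformed Gaussian ensemble is symmetric and log-convex. Section~\ref{model} describes the model, section~\ref{results} states the results, and the appendices contain the proofs.

\section{A Class of Deformed Matrix Ensembles}\label{model}

\subsection{Model Description and Notation}

Let $\Hc_N$ be the real vector space of $N\times N$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrices, with the Hilbert--Schmidt norm $\|\cdot\|_\HS$. Fix $L>0$. A real-valued function $U$ on a Euclidean space is {\em $L$-semiconcave} if $U(x)-L|x|^2/2$ is concave. For smooth $U$ this means $\nabla^2U\preceq L\,{\rm Id}$. No lower bound on the Hessian is imposed.

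\begin{defn}\label{def.matrix}
A random matrix $H\in\Hc_N$ is $L$-regular if it has a Lebesgue density $e^{-U}$ with $U$ $L$-semiconcave.
\end{defn}

Semiconcavity is preserved by translation. Hence, if $W$ is $L$-regular, so is $A+W$ for every $A\in\Hc_N$. The definition covers the following choices of $W$:
\begin{enumerate}
\item The GOE and GUE with off-diagonal entries of variance one, with $L=1/2$ and $L=1$, respectively.
\item Any Gaussian matrix whose covariance operator on $\Hc_N$ is at least $\sigma^2\,{\rm Id}$, with $L=\sigma^{-2}$. The variances and correlations are otherwise arbitrary.
\item Any matrix whose real coordinates on and above the diagonal are independent, with densities $e^{-v_j}$ satisfying $v_j''\le L$. Examples are logistic entries ($L=1/2$) and Student entries with $\nu$ degrees of freedom ($L=1+1/\nu$), including Cauchy entries.
\end{enumerate}
The logistic and Student laws have no Gaussian convolution factor, so the third case cannot be reduced to the first by conditioning.

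We write $\lambda=(\lambda_1,\dots,\lambda_N)$ for the eigenvalues listed in uniformly random order, $\lambda_{(1)}\le\dots\le\lambda_{(N)}$ for their ordered values, and $\Nc(I)$ for the number of eigenvalues in $I$. We put $\Delta(x)=\prod_{a<b}|x_a-x_b|$ for a vector $x$ of any length. Throughout, $C$ denotes a finite constant that depends only on $\beta$ and may change from line to line.

\subsection{The Joint Distribution of the Eigenvalues}

\begin{defn}\label{def.gas}
Let $\beta>0$. A random vector $\lambda\in\R^N$ is an $L$-regular $\beta$-gas if it has a density
\begin{equation}\label{gas}
 p(\lambda)=\Delta(\lambda)^\beta e^{-V(\lambda)},
\end{equation}
where $V$ is $L$-semiconcave and invariant under permutations of the coordinates.
\end{defn}

The choice $V(\lambda)=L|\lambda|^2/2+{\rm const}$ gives the Gaussian $\beta$-ensemble. Definition~\ref{def.gas} says exactly that the likelihood ratio against this reference ensemble is symmetric and log-convex. These two properties survive averaging over the unknown eigenvectors.

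\begin{lemma}\label{lem.weyl}
The eigenvalues of an $L$-regular matrix form an $L$-regular $\beta$-gas.
\end{lemma}
\begin{proof}
See Appendix A.
\end{proof}

\section{Results on Level Repulsion}\label{results}

All statements in this section hold for every $L$-regular $\beta$-gas. By Lemma~\ref{lem.weyl}, they hold for the eigenvalues of every $L$-regular matrix.

\subsection{The Number of Eigenvalues near an Energy}

For $E\in\R$ and $\delta>0$, define the smoothed count
\begin{equation}\label{Qdef}
 Q_{E,\delta}=\sum_{a=1}^N\frac{\delta^2}{(\lambda_a-E)^2+\delta^2}.
\end{equation}
The first step is to control its exponential moments at every energy and every scale.

\begin{lemma}\label{lem.count}
For $t\ge0$, let
\begin{equation}\label{qdef}
 q_t=\left(\frac{4LN\delta^2}{\beta}+\frac{4\,(t+2+\beta/2)^2}{\beta^2}\right)^{1/2}.
\end{equation}
Then $Q=Q_{E,\delta}$ satisfies
\[
 \Ex Q\le q_0
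 \qquad\text{and}\qquad
 \Ex\left[Qe^{tQ}\right]\le 2e^{2tq_t}\,\Ex Q .
\]
\end{lemma}
\begin{proof}
See Appendix B.
\end{proof}

The proof applies a loop equation to a nonlinear weight of the Stieltjes transform, in the spirit of Johansson \cite{Johansson} and of Bourgade, Mody and Pain \cite{BMP}. In those works the potential is known. Here $\nabla V$ may be arbitrarily large, and we use a test field built from pairwise separations, against which $\nabla V$ has a one-sided bound. The outcome is a finite-$N$ counterpart of Biane's bound on the Stieltjes transform of a free convolution with a semicircle law \cite{Biane}.

\subsection{Correlation Functions and Repulsion of Every Order}

For $1\le k\le N$, let
\[
 \rho_k(x)=\frac{N!}{(N-k)!}\int_{\R^{N-k}}p(x,y)\,dy,\qquad x\in\R^k,
\]
be the $k$-point correlation function. The next result bounds it on windows of the natural length for $k$ eigenvalues.

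\begin{prop}\label{prop.corr}
Let $1\le k\le N$, $E\in\R$ and $\delta=k/\sqrt{LN}$. For all $x\in[E-\delta,E+\delta]^k$,
\begin{equation}\label{corr}
 \frac{\rho_k(x)}{k!}\le\left(\frac{C}{\delta}\right)^{d_k}\Delta(x)^\beta\;\frac{\Ex Q_{E,\delta}}{k}.
\end{equation}
Moreover, $\Ex Q_{E,\delta}\le Ck$.
\end{prop}
\begin{proof}
See Appendix C.
\end{proof}

The proof moves $k$ eigenvalues by independent centered displacements and applies Jensen's inequality. This step is related to the isotropic averaging used by Thoma \cite{Thoma} for Coulomb gases. Integrating \eqref{corr} gives our main result.

\begin{prop}\label{prop.main}
For every $1\le k\le N$ and every bounded interval $I$,
\begin{equation}\label{main}
 \Pr\left(\Nc(I)\ge k\right)\le\left(\frac{C\sqrt{LN}\,|I|}{k}\right)^{k+\beta k(k-1)/2}.
\end{equation}
If $|I|\le 2k/\sqrt{LN}$, the same bound holds for $\Ex\binom{\Nc(I)}{k}$.
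\end{prop}
\begin{proof}
See Appendix D.1.
\end{proof}

\begin{note}
The exponent in \eqref{main} is optimal for every ensemble in the class. Fix $N$ and $E$, and let $I$ shrink to $E$. Restrict $N-k$ coordinates to disjoint compact intervals away from $E$. Since $V$ is continuous, \eqref{gas} gives $\Pr(\Nc(I)\ge k)\ge c\int_{I^k}\Delta(x)^\beta dx=c'|I|^{d_k}$, with $c'>0$ independent of $|I|$.
\end{note}

\begin{note}
The scale $\sqrt N$ cannot be reduced, because it is the order of the eigenvalue density of the GOE and GUE at the origin. When $\sqrt{LN}\,|I|$ is fixed and $k$ grows, \eqref{main} is $\exp\{-\frac{\beta}{2}k^2\log k+O(k^2)\}$. This agrees with the overcrowding asymptotics of Holcomb and Valk\'o \cite{HV} for the bulk limit of the Gaussian $\beta$-ensemble.
\end{note}

\section{Application to Smoothed Eigenvalue Problems}

We now return to Motivating Example 1. The case $k=1$ of Proposition~\ref{prop.main} controls the inverse.

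\begin{prop}\label{prop.inverse}
Let $A\in\Hc_N$ be arbitrary, let $W$ be $L$-regular, and put $H=A+W$. For every interval $I$, every $E\in\R$ and every $t>0$,
\[
 \Ex\,\Nc(I)\le C\sqrt{LN}\,|I|
 \qquad\text{and}\qquad
 \Pr\left(\|(H-E)^{-1}\|_\HS\ge t\right)\le\frac{C\sqrt{LN}}{t}.
\]
\end{prop}
\begin{proof}
See Appendix D.2.
\end{proof}

For GOE and GUE noise these two bounds are due to \cite{APSSS}. Proposition~\ref{prop.inverse} extends them, with the same dependence on $N$, to all of the non-Gaussian ensembles in section~\ref{model}.

To control all gaps at once, we must integrate over the energy. A union bound over windows would depend on $\|A\|$. The last factor in \eqref{corr} avoids this dependence, because its integral over $E$ is known exactly.

\begin{prop}\label{prop.gap}
For every $L$-regular $\beta$-gas, every $2\le k\le N$ and every $\eta>0$,
\begin{equation}\label{gap}
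 \Ex\,\#\left\{i:\lambda_{(i+k-1)}-\lambda_{(i)}\le\eta\right\}
 \le\frac{N}{k}\left(\frac{C\sqrt{LN}\,\eta}{k}\right)^{d_k-1}.
\end{equation}
In particular,
\[
 \Pr\left(\min_i\,(\lambda_{(i+1)}-\lambda_{(i)})\le\eta\right)\le CN\left(\sqrt{LN}\,\eta\right)^{1+\beta}.
\]
\end{prop}
\begin{proof}
See Appendix D.3.
\end{proof}

For bounded $L$, the smallest gap of $A+W$ is therefore at least of order $N^{-1}$ in the real case and $N^{-5/6}$ in the complex case, whatever $A$ may be. These are the orders of the smallest gaps of the GOE \cite{FTW} and the GUE \cite{BAB} themselves. For GOE or GUE noise, gaps indexed by rank can also be compared with those of the undeformed ensemble by coupling two Dyson Brownian motions. That route needs a Gaussian component in the noise, which Proposition~\ref{prop.gap} does not.

\section{Discussion}

We have shown that an arbitrary deformation cannot weaken level repulsion by more than a constant change of scale, as long as the noise is regular in the sense of Definition~\ref{def.matrix}. The bounds are uniform in the deformation. They therefore remain valid when $A$ is random and independent of $W$, which is the situation of Motivating Example 2.

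Some nondegeneracy of the noise is necessary. If $A=0$ and $W$ is diagonal with independent standard normal entries, the eigenvalues are independent and the exponent is $k$. For this reason our repulsion bound applies to a single full block, and we make no such claim for the whole spectrum of a band matrix.

Our hypothesis is also stronger than boundedness of the entry densities. It excludes uniform and Laplace entries, for example. We do not know whether \eqref{main} holds for all independent entries with bounded densities.

\appendix

\section{The Eigenvalue Density}

We prove Lemma~\ref{lem.weyl}. Let $dO$ be the Haar probability measure on the orthogonal group ($\beta=1$) or the unitary group ($\beta=2$), and write $D_\lambda={\rm diag}(\lambda)$. The Weyl integration formula \cite[Section 4.1]{AGZ} states that, for measurable $F\ge0$,
\[
 \int_{\Hc_N}F(H)\,dH=c_{N,\beta}\int_{\R^N}\int F(OD_\lambda O^*)\,dO\;\Delta(\lambda)^\beta\,d\lambda .
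\]
Thus the eigenvalues have the density \eqref{gas} with
\[
 e^{-V(\lambda)}=c_{N,\beta}\int e^{-U(OD_\lambda O^*)}\,dO .
\]
The integral is positive and finite, because $U$ is continuous and the group is compact. It is symmetric in $\lambda$, because the group contains the permutation matrices.

Put $\Phi(H)=L\|H\|_\HS^2/2-U(H)$, which is convex. Since $\|OD_\lambda O^*\|_\HS=|\lambda|$,
\[
 \exp\left(\frac{L|\lambda|^2}{2}-V(\lambda)\right)=c_{N,\beta}\int\exp\left(\Phi(OD_\lambda O^*)\right)dO .
\]
For each $O$, the integrand is log-convex in $\lambda$. By H\"older's inequality, so is the integral. Hence $V$ is $L$-semiconcave. \qed

\section{Exponential Moments of the Local Count}

We prove Lemma~\ref{lem.count}. The vector $u$ with coordinates $u_a=(\lambda_a-E)/\delta$ is a $\kappa$-regular $\beta$-gas, where
\begin{equation}\label{kappa}
 \kappa=L\delta^2 .
\end{equation}
In this appendix and the next, $p$ and $V$ denote the density and the potential of $u$.

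\subsection{The Test Field}

Define
\[
 G_a=\frac{1}{u_a-{\rm i}},\qquad w_a=\im G_a=|G_a|^2=\frac{1}{1+u_a^2},\qquad M=\sum_aG_a .
\]
Then $Q=\sum_aw_a=\im M$, so $Q\le|M|\le N$. We use the vector field $g$ with components
\begin{equation}\label{field}
 g_a=-\im(\overline M G_a)=w_a\sum_bw_b(u_a-u_b).
\end{equation}
The two expressions agree because ${\rm Re}\,G_a=u_aw_a$. The field is smooth and bounded, and so are its first derivatives. We need four estimates.

{\bf The potential.}
The function $\varphi(u)=\kappa|u|^2/2-V(u)$ is convex and symmetric. Let $u$ be a point of differentiability, and let $u'$ be obtained by exchanging $u_a$ and $u_b$. Then $0=\varphi(u')-\varphi(u)\ge\nabla\varphi(u)\cdot(u'-u)$, which gives
\[
 (u_a-u_b)(\partial_aV-\partial_bV)\le\kappa\,(u_a-u_b)^2 .
\]
By the second expression in \eqref{field}, almost everywhere,
\begin{equation}\label{e1}
\begin{aligned}
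 g\cdot\nabla V&=\sum_{a<b}w_aw_b(u_a-u_b)(\partial_aV-\partial_bV)\\
 &\le\kappa\left[Q\sum_aw_au_a^2-\Big(\sum_aw_au_a\Big)^2\right]\le\kappa NQ .
\end{aligned}
\end{equation}

{\bf The interaction.}
We have $G_a-G_b=-(u_a-u_b)G_aG_b$ and $|\sum_aG_a^2|\le Q$. Therefore
\begin{equation}\label{e2}
\begin{aligned}
 S:=\sum_{a<b}\frac{g_a-g_b}{u_a-u_b}
 &=\frac12\,\im\Big(\overline M\Big(M^2-\sum_aG_a^2\Big)\Big)\\
 &\ge\frac12|M|^2Q-\frac12|M|Q .
\end{aligned}
\end{equation}
The first line also shows that $S$ is bounded.

{\bf The divergence.}
Since $\partial_aG_a=\partial_aM=-G_a^2$,
\[
 \partial_ag_a=\im(\overline MG_a^2)+\im(\overline{G_a}^{\,2}G_a)=\im(\overline MG_a^2)-w_a^2 .
\]
Using $\sum_aw_a^2\le Q^2\le|M|Q$, we obtain
\begin{equation}\label{e3}
 \dv g\ge-2|M|Q .
\end{equation}

{\bf The derivative of the count.}
We have $|\partial_aQ|=2|u_a|w_a^2\le w_a$ and $|g_a|\le|M|$. Hence
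\begin{equation}\label{e4}
 |g\cdot\nabla Q|\le|M|Q .
\end{equation}

\subsection{Integration by Parts}

The potential $V$ is locally Lipschitz. Because $\beta>0$, the function $\Delta^\beta$ is locally absolutely continuous on almost every coordinate line and has a locally integrable gradient. Thus $p\in W^{1,1}_{\rm loc}(\R^N)$.

Let $\chi$ be a smooth compactly supported function with $0\le\chi\le1$ and $\chi=1$ near the origin, and put $\chi_n(u)=\chi(u/n)$. The divergence of $\chi_ne^{tQ}p\,g$ integrates to zero, so
\[
 \Ex\left[\chi_ne^{tQ}\left(\dv g+t\,g\cdot\nabla Q+\beta S\right)\right]
 +\Ex\left[e^{tQ}g\cdot\nabla\chi_n\right]
 =\Ex\left[\chi_ne^{tQ}g\cdot\nabla V\right].
\]
By \eqref{e1}, the right side is at most $\kappa N\,\Ex[Qe^{tQ}]$. The integrands on the left are uniformly bounded, and $\nabla\chi_n\to0$ uniformly. Letting $n\to\infty$ and applying \eqref{e2}--\eqref{e4}, we get
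\[
 \Ex\left[Qe^{tQ}\left(\frac\beta2|M|^2-b|M|-\kappa N\right)\right]\le0,
 \qquad b=t+2+\frac\beta2 .
\]
Now
\[
 \frac\beta2|M|^2-b|M|\ \ge\ \frac\beta4|M|^2-\frac{b^2}{\beta}\ \ge\ \frac\beta4Q^2-\frac{b^2}{\beta}.
\]
With $q_t$ as in \eqref{qdef}, it follows that
\begin{equation}\label{loop}
 \Ex\left[Qe^{tQ}\left(Q^2-q_t^2\right)\right]\le0 .
\end{equation}

At $t=0$, Jensen's inequality and \eqref{loop} give $(\Ex Q)^3\le\Ex Q^3\le q_0^2\,\Ex Q$. This proves the first claim.

For the second, note that $Q^2-q_t^2$ is at least $3q_t^2$ on $\{Q>2q_t\}$, is nonnegative on $\{Q>q_t\}$, and is at least $-q_t^2$ everywhere. So \eqref{loop} implies
\[
 3\,\Ex\left[Qe^{tQ};\,Q>2q_t\right]\le\Ex\left[Qe^{tQ};\,Q\le q_t\right]\le e^{tq_t}\,\Ex Q .
\]
Adding $\Ex[Qe^{tQ};\,Q\le2q_t]\le e^{2tq_t}\,\Ex Q$ completes the proof. \qed

\section{The Bound on Correlation Functions}

We prove Proposition~\ref{prop.corr} in the rescaled coordinates of Appendix B. Since $\delta=k/\sqrt{LN}$, equation \eqref{kappa} gives $\kappa N=k^2$.

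\subsection{Two Logarithmic Averages}

Let $\xi$ be uniform on $[-1,1]$. We claim that
\begin{equation}\label{logs}
\begin{aligned}
 \Ex\log|c+\xi|&\ge-1 &&(c\in\R),\\
 \Ex\log|c+\xi|&\ge\log|c|-\frac{2}{1+c^2} &&(c\ne0).
\end{aligned}
\end{equation}
Among intervals of length two, the integral of $\log|s|$ is smallest on $[-1,1]$, where it equals $-2$. This proves the first inequality. The second follows from the first when $|c|\le1$. When $|c|>1$, symmetry of $\xi$ gives
\[
 \Ex\log\left|1+\frac\xi c\right|=\frac12\,\Ex\log\left(1-\frac{\xi^2}{c^2}\right)
 =-\sum_{j\ge1}\frac{c^{-2j}}{2j(2j+1)}\ge-\frac1{c^2}\ge-\frac2{1+c^2}.
\]

\subsection{Averaging over the Positions of a Cluster}

Write $u=(x,y)$ with $x\in\R^k$ and $y\in\R^{N-k}$, and let $Q(y)=\sum_b(1+y_b^2)^{-1}$. Fix $x\in[-1,1]^k$ and $y$ such that $p(x,y)>0$. Let $\xi_1,\dots,\xi_k$ be independent and uniform on $[-1,1]$, and now write $\xi$ for the vector they form. We estimate each part of $\Ex_\xi\log p(x+\xi,y)$.

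\begin{enumerate}
\item Semiconcavity and $\Ex\xi=0$ give
\[
 \Ex_\xi V(x+\xi,y)\le V(x,y)+\frac\kappa2\,\Ex|\xi|^2=V(x,y)+\frac{\kappa k}{6}.
\]
\item For each pair $a<a'$, condition on $\xi_{a'}$ and apply the first inequality in \eqref{logs}. Summing over pairs gives
\[
 \Ex_\xi\log\Delta(x+\xi)\ge-\frac{k(k-1)}2 .
\]
\item Since $|x_a|\le1$, we have $1+y_b^2\le3\,(1+(x_a-y_b)^2)$. The second inequality in \eqref{logs} therefore gives
\[
 \sum_{a,b}\Ex_\xi\log|x_a+\xi_a-y_b|\ge\sum_{a,b}\log|x_a-y_b|-6k\,Q(y).
\]
\end{enumerate}
The factor $\Delta(y)^\beta$ does not change. Put $B=\beta k(k-1)/2+\kappa k/6$. Jensen's inequality yields
\[
 \Ex_\xi\,p(x+\xi,y)\ge\frac{p(x,y)}{\Delta(x)^\beta}\,e^{-B-6\beta kQ(y)} .
\]
The left side is at most $\int_{J^k}p(x',y)\,dx'$, where $J=[-2,2]$. Consequently,
\begin{equation}\label{pointwise}
 p(x,y)\le\Delta(x)^\beta\,e^{B}\int_{J^k}e^{6\beta kQ(y)}\,p(x',y)\,dx' .
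\end{equation}
This inequality is trivially true when $p(x,y)=0$.

\subsection{Completion of the Proof}

In \eqref{pointwise}, bound $Q(y)$ by the full count $Q$ of the configuration $(x',y)$. Then integrate over $y$ and multiply by $\binom Nk$. By exchangeability, the correlation function $\widetilde\rho_k$ of the rescaled gas satisfies
\[
 \frac{\widetilde\rho_k(x)}{k!}\le\Delta(x)^\beta\,e^B\,\Ex\left[\binom{n_J}{k}e^{6\beta kQ}\right],
\]
where $n_J$ is the number of coordinates of $u$ in $J$. Each such coordinate contributes at least $1/5$ to $Q$, so $n_J\le5Q$ and
\[
 \binom{n_J}{k}\le\frac{n_J}{k}\,2^{n_J}\le\frac{5Q}{k}\,e^{4Q}.
\]
Lemma~\ref{lem.count}, applied with $t=6\beta k+4$, now gives
\[
 \frac{\widetilde\rho_k(x)}{k!}\le10\,e^{B+2tq_t}\,\Delta(x)^\beta\,\frac{\Ex Q}{k}.
\]

It remains to bound the constants. Since $LN\delta^2=k^2$, both $t$ and $q_t$ are at most $Ck$. Since $k\le N$, we have $\kappa k=k^3/N\le k^2$. Hence $B+2tq_t\le Ck^2$. Also $d_k\ge\min(1,\beta/2)\,k^2$, and so $10\,e^{B+2tq_t}\le C^{d_k}$.

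Returning to the original coordinates contributes a factor $\delta^{-k}$ from the density and a factor $\delta^{-\beta k(k-1)/2}$ from $\Delta(x)^\beta$. This proves \eqref{corr}. Finally, Lemma~\ref{lem.count} gives $\Ex Q\le q_0\le Ck$. \qed

\section{Repulsion, Inverses and Gaps}

\subsection{Proof of Proposition \ref{prop.main}}

Let $\delta=k/\sqrt{LN}$, and let $I$ have midpoint $E$ and length at most $2\delta$. On $I^k$ we have $\Delta(x)\le|I|^{k(k-1)/2}$. Integrating \eqref{corr} gives
\begin{equation}\label{binom}
 \Ex\binom{\Nc(I)}{k}=\int_{I^k}\frac{\rho_k(x)}{k!}\,dx
 \le\left(\frac{C|I|}{\delta}\right)^{d_k}\frac{\Ex Q_{E,\delta}}{k}.
\end{equation}
The last factor is at most $C$, and it can be absorbed because $d_k\ge1$. This proves the bound on the binomial moment. The binomial coefficient is at least one when $\Nc(I)\ge k$, so \eqref{main} follows. If $|I|>2\delta$, the right side of \eqref{main} exceeds one for $C\ge1$, and there is nothing to prove. \qed

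\subsection{Proof of Proposition \ref{prop.inverse}}

Proposition~\ref{prop.corr} with $k=1$ gives $\rho_1\le D:=C\sqrt{LN}$ on all of $\R$. This is the first claim.

For the second, the probability that some eigenvalue lies within $1/t$ of $E$ is at most $2D/t$. The remaining eigenvalues satisfy
\[
 \Ex\sum_{a:\,|\lambda_a-E|>1/t}\frac1{(\lambda_a-E)^2}\le2D\int_{1/t}^\infty\frac{ds}{s^2}=2Dt .
\]
By Markov's inequality, this sum is at least $t^2$ with probability at most $2D/t$. Adding the two probabilities completes the proof. \qed

\subsection{Proof of Proposition \ref{prop.gap}}

Let $\delta=k/\sqrt{LN}$, and let $K$ be the number of indices counted in \eqref{gap}. If $\eta>\delta$, then
\[
 K\le N\le\frac Nk\,2^{k-1}\le\frac Nk\left(\frac{2\eta}{\delta}\right)^{d_k-1},
\]
as required.

Suppose that $\eta\le\delta$. If the index $i$ is counted, then $\lambda_{(i)},\dots,\lambda_{(i+k-1)}$ all lie in $[E-\eta,E+\eta]$ for every $E\in[\lambda_{(i)},\lambda_{(i)}+\eta]$. Different indices give different sets of $k$ eigenvalues, so
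\[
 \eta K\le\int_\R\binom{\Nc([E-\eta,E+\eta])}{k}\,dE .
\]
By \eqref{Qdef}, $\int_\R Q_{E,\delta}\,dE=\pi\delta N$ for every configuration. Taking expectations and using \eqref{binom}, we obtain
\[
 \Ex K\le\frac1\eta\left(\frac{2C\eta}{\delta}\right)^{d_k}\frac{\pi\delta N}{k}
 =\frac{2\pi CN}{k}\left(\frac{2C\eta}{\delta}\right)^{d_k-1}.
\]
Since $d_k-1\ge1$, the factor $2\pi C$ can be absorbed, which proves \eqref{gap}. The statement on the smallest gap follows from Markov's inequality and $d_2-1=1+\beta$. \qed

\end{document}
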